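# Sharp Quantitative Carleson ε² Estimates and the Positivity Set of the Alt-Caffarelli-Friedman Monotonicity Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems about an arbitrary pair of disjoint open sets in $\mathbb R^n$, in terms of the characteristic constants $\alpha_1(x,r),\alpha_2(x,r)$ of their traces on spheres. The first is a quantitative form of Carleson's $\varepsilon^2$ conjecture in every dimension. The points of the unit ball at which
$$\int_0^1\min\{1,|\alpha_1-1|+|\alpha_2-1|\}^2\,\frac{dr}r\le M$$
form a rectifiable set of measure at most $Ce^{CM}$. The exponential growth is optimal. This square function, proposed by Allen, Kriventsov and Neumayer, is smaller than the spectral one for which rectifiability was known.

The second theorem identifies, up to a null set and for arbitrary domains, the set where the Alt-Caffarelli-Friedman (ACF) formula of the Green functions has a positive limit. It is the set of weak double cone points, and it is exactly where the two harmonic measures are mutually absolutely continuous. For $n\ge4$ it is also the set where the Friedland-Hayman deficit $\alpha_1+\alpha_2-2$ is Dini integrable. This last equivalence is false for $n=3$.

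## 1. Introduction

Let $n\ge2$, and let $V$ be an open subset of the unit sphere $S=S^{n-1}$ with first Dirichlet eigenvalue $\lambda_1(V)$. The characteristic constant $\alpha(V)\geq0$ is defined by
$$\alpha(\alpha+n-2)=\lambda_1(V),$$
with $\alpha(\emptyset)=\infty$. A hemisphere has $\alpha=1$. The Friedland-Hayman inequality [FH] states that $\alpha(V_1)+\alpha(V_2)\ge2$ when $V_1$ and $V_2$ are disjoint.

Given disjoint open sets $\Omega_1,\Omega_2\subset\mathbb R^n$, put $V_i(x,r)=\{\zeta\in S:x+r\zeta\in\Omega_i\}$ and $\alpha_i(x,r)=\alpha(V_i(x,r))$. We measure the failure of these sets to be complementary hemispheres by
$$D(x,r)=\min\{1,\alpha_1+\alpha_2-2\},\qquad \Lambda(x,r)=\min\{1,|\alpha_1-1|+|\alpha_2-1|\}.$$
By [AKN1, Lemmas 2.2 and 2.6],
$$\Lambda^2\lesssim D\le\Lambda. \tag{1.1}$$
The first inequality cannot be reversed when $n\ge3$. If the equator is displaced by $t$ times a spherical harmonic of degree two, then $D\approx t^2$ while $\Lambda^2\approx t^4$. We set
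$$\mathcal D=\Big\{x:\int_0^1D(x,r)\frac{dr}r<\infty\Big\}\ \subset\ \mathcal L=\Big\{x:\int_0^1\Lambda(x,r)^2\frac{dr}r<\infty\Big\}.$$

Throughout, $\sigma=\mathcal H^{n-1}$. A set is *rectifiable* if countably many Lipschitz graphs cover it up to a $\sigma$-null set. Our first main theorem requires nothing of $\Omega_1$ and $\Omega_2$.

**Theorem 1.1** (Sharp quantitative $\varepsilon^2$ theorem). *Let $n\ge2$, and let $\Omega_1,\Omega_2\subset\mathbb R^n$ be disjoint open sets. Then $\mathcal L$ is rectifiable, and there is $C=C(n)$ such that for all $M\ge0$,*
$$\sigma\Big(\Big\{x\in B_1:\int_0^1\Lambda(x,r)^2\frac{dr}r\le M\Big\}\Big)\le Ce^{CM}. \tag{1.2}$$
*Both conclusions also hold for disjoint Borel sets, with $\Lambda$ replaced by*
$$\varepsilon(x,r)=\inf_{\nu\in S}\sigma\big((\{\zeta\cdot\nu>0\}\setminus V_1)\cup(\{\zeta\cdot\nu<0\}\setminus V_2)\big).$$

**Remark 1.2** (Optimality of the exponential). Let $\Omega_1$ and $\Omega_2$ consist of alternating slabs of width $e^{-M}$. On the interfaces, $\Lambda(x,r)=0$ for $r<e^{-M}$, so the left side of (1.2) is comparable to $e^M$. The constant $C$ in (1.2) comes from a compactness argument and is not explicit.

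In the plane, $\Lambda$ is comparable to Carleson's $\varepsilon$-function. His conjecture, that its square function detects the tangent points of a Jordan curve, was proved by Jaye, Tolsa and Villa [JTV]. In higher dimensions, Fleschler, Tolsa and Villa [FTV1, FTV2] proved that the set where $\int\varepsilon^2\,dr/r<\infty$ is rectifiable. Using the quantitative Faber-Krahn inequalities of [BDV, AKN1], they also showed that $\varepsilon^2\lesssim D$, so $\mathcal D$ is rectifiable. Quantitative versions are known for Ahlfors regular boundaries [CTV]; see also [CET] and the survey [T]. To our knowledge, (1.2) is new even for Jordan curves. It is the analogue of the estimate of Bishop and Jones [BJ] for $\beta$-numbers.

The larger set $\mathcal L$ was introduced, with eigenvalues in place of characteristic constants, by Allen, Kriventsov and Neumayer [AKN2, Section 2.2]. They asked under which assumptions it coincides with the rectifiable part of the boundary. Theorem 1.1 gives one inclusion with no assumptions, and the next corollary gives an exact description for thick boundaries.

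Write $X(e,\gamma)=\{y:y\cdot e\ge\gamma|y|\}$. We call $x$ a *tangent point* if there is $e\in S$ such that, for every $\gamma\in(0,1)$, the punctured cones $x+X(e,\gamma)$ and $x-X(e,\gamma)$ lie near $x$ in $\Omega_1$ and $\Omega_2$ respectively.

**Corollary 1.3** (Tangent points). *Let $n\ge3$. Suppose that for some $s>n-2$ and $c>0$,*
$$\mathcal H^s_\infty\big(\bar B_r(\xi)\setminus(\Omega_1\cup\Omega_2)\big)\ge cr^s\quad\text{for all }\xi\in\partial\Omega_1\cup\partial\Omega_2\text{ and }r<c. \tag{1.3}$$
*Then $\mathcal L$ equals the set of tangent points up to a $\sigma$-null set.*

Condition (1.3) is equivalent to the capacity density condition [Lw]. Under that condition, the corresponding statement for $\mathcal D$ is in [FTV1].

We now turn to the ACF formula, and drop all thickness assumptions. Let $n\ge3$, and let $\Omega_1,\Omega_2$ be disjoint domains. Let $\omega_i$ and $u_i$ be the harmonic measure and the Green function of $\Omega_i$ with a fixed pole, with $u_i$ extended by zero. Put
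$$J_x(r)=\frac1{r^4}\prod_{i=1}^2\int_{B_r(x)}\frac{|\nabla u_i|^2}{|y-x|^{n-2}}\,dy,\qquad \mathcal J=\Big\{x:\limsup_{r\to0}J_x(r)>0\Big\}.$$

In [AKN1], $(\log J)'$ is bounded below by a sum of three nonnegative terms. Only one of them, $\frac2r(\alpha_1+\alpha_2-2)$, depends on the domains alone. It yields $\mathcal J\subset\mathcal D$. The other two terms measure how far the $u_i$ are from homogeneous extensions of eigenfunctions, and it is natural to ask whether they can force $J_x(0^+)=0$ by themselves. More generally, [AKN2, Section 2.2] asks which geometric conditions make $J_x(0^+)$ positive almost everywhere.

Let $\operatorname{Cap}$ denote Newtonian capacity. With $X_k=X(e,\gamma)\cap\{2^{-k-1}\le|y|\le2^{-k}\}$, define
$$W(x,e,\gamma)=\sum_{k\ge0}2^{k(n-2)}\Big[\operatorname{Cap}\big((x+X_k)\setminus\Omega_1\big)+\operatorname{Cap}\big((x-X_k)\setminus\Omega_2\big)\Big].$$
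Following Bishop [Bi1], we call $x$ a *weak double cone point* if this sum is finite for some $e\in S$ and $\gamma\in(0,1)$. The set of such points is denoted by $\mathcal W$.

**Theorem 1.4** (The positivity set of the ACF formula). *Let $n\ge3$, and let $\Omega_1,\Omega_2\subset\mathbb R^n$ be arbitrary disjoint domains.*

1. *The sets $\mathcal J$ and $\mathcal W$ agree up to a $\sigma$-null set.*
2. *The measures $\omega_1\wedge\omega_2$ and $\sigma|_{\mathcal W}$ are mutually absolutely continuous. In particular, $\omega_1\perp\omega_2$ if and only if $\sigma(\mathcal W)=0$.*
3. *If $n\ge4$, then $\mathcal D$ and $\mathcal W$ agree up to a $\sigma$-null set. Hence $\omega_1\perp\omega_2$ if and only if $\sigma(\mathcal D)=0$.*
4. *If $n=3$, there are domains for which $\mathcal D$ contains a plane, while $\sigma(\mathcal J)=0$ and $\omega_1\perp\omega_2$.*

Thus, from dimension four on, the Friedland-Hayman deficit alone decides at almost every point whether the ACF limit is positive.

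In the plane, mutual singularity was characterized by Bishop, Carleson, Garnett and Jones [BCGJ] for Jordan domains, and by Bishop [Bi1] for general domains. The higher dimensional problem was raised in [Bi2]. After the work of Kenig, Preiss and Toro [KPT], Azzam, Mourgoglou and Tolsa [AMT] characterized singularity by tangent points under the capacity density condition. For general domains, Azzam, Mourgoglou, Tolsa and Volberg [AMTV] proved that mutual absolute continuity implies rectifiability. We use their theorem for one direction of (2). Rectifiability of the positivity set of the ACF formula was proved in [AKN2].

### 1.1. Proofs of the main theorems

For Theorem 1.1 we follow a plan from [JTV, FTV1], which goes back to Léger [Lg]. A stopping time argument produces a Lipschitz graph, and Plancherel's theorem bounds its slope by a smooth square function. Two further ideas are needed.

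First, $\Lambda$ does not control the distance to a half-space linearly. It controls only the signed volume on each sphere and the volume of holes away from some equator, and that equator may depend wildly on the radius. We overcome this by comparing spheres with two different centers.

Second, we place no measure on the set under study. We cover it by pieces that carry the unspent part of the square function as an exponential weight. This is in the spirit of the coverings of Naber and Valtorta [NV], and it gives (1.2).

For Theorem 1.4 we prove $\mathcal W\subset\mathcal J\subset\mathcal D\subset\mathcal W$ up to null sets. The first inclusion is a minimal thinness argument of classical type (see [Do]). For the last, we must recover Newtonian capacity from the capacities of spherical slices. We use Mattila's method [M], which was also applied to spheres in [FTV1], at the critical exponent. It loses nothing when $n\ge4$ and loses a logarithm when $n=3$. The example in (4) shows that this loss is real.

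Section 2 contains the proof of Theorem 1.1. Corollary 1.3 and Theorem 1.4 are proved in Section 3.

## 2. Quantitative rectifiability for the spectral square function

We deduce Theorem 1.1 from a statement about bounded functions. For a Borel function $f:\mathbb R^n\to[-1,1]$, set
$$a(x,\rho)=\Big|\int_Sf(x+\rho\zeta)\,d\zeta\Big|,\qquad h(x,\rho)=\min_{\nu\in S}\int_S(\zeta\cdot\nu)^2\big|f(x+\rho\zeta)-\operatorname{sgn}(\zeta\cdot\nu)\big|\,d\zeta .$$
Let $\nu(x,\rho)$ be a Borel choice of minimizer. Splitting the sphere at $|\zeta\cdot\nu|=h^{1/3}$ gives
$$\int_S\big|f(x+\rho\zeta)-\operatorname{sgn}(\zeta\cdot\nu(x,\rho))\big|\,d\zeta\lesssim h(x,\rho)^{1/3}. \tag{2.1}$$
Put $\kappa=a+h$ and $\mathcal E(x,r)=\int_0^r\kappa(x,\rho)^2\,d\rho/\rho$.

**Theorem 2.1.** *For every $M\ge0$, the set $\{x\in B_1:\mathcal E(x,1)\le M\}$ is rectifiable and has $\sigma$-measure at most $Ce^{CM}$, where $C=C(n)$.*

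For $f=1_{\Omega_1}-1_{\Omega_2}$ we clearly have $\kappa\lesssim\varepsilon(x,\rho)$. Lemma 2.2 below and (1.1) give $\kappa\lesssim\Lambda$. So Theorem 2.1 implies Theorem 1.1.

### 2.1. Stability for the Friedland-Hayman inequality

For compact $K\subset S$, let
$$\operatorname{cap}(K)=\inf\{\|v\|_{H^1(S)}^2:v\text{ Lipschitz},\ v>1\text{ on }K\}.$$
The next lemma says that $D$ controls both the volume and the capacity of holes linearly.

**Lemma 2.2.** *Let $V_1,V_2\subset S$ be disjoint open sets, and let $g=1_{V_1}-1_{V_2}$. Then $|\int_Sg|\lesssim\Lambda$. Moreover, there is $\nu\in S$ such that*
$$\int_S(\zeta\cdot\nu)^2|g-\operatorname{sgn}(\zeta\cdot\nu)|\lesssim D$$
*and, for all $\gamma\in(0,1)$,*
$$\operatorname{cap}(\{\zeta\cdot\nu\ge\gamma\}\setminus V_1)+\operatorname{cap}(\{\zeta\cdot\nu\le-\gamma\}\setminus V_2)\lesssim\gamma^{-2}D.$$

*Proof.* We may assume that $D$, and hence $\Lambda$, is small. The eigenvalue of a spherical cap has nonzero derivative with respect to its volume. So the Faber-Krahn inequality gives $|V_i|\ge|S|/2-C\Lambda$. Since $|V_1|+|V_2|\le|S|$, the first claim follows.

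Let $\varphi_i\ge0$ be $L^2$-normalized first eigenfunctions, with eigenvalues $\lambda^i$. By (1.1),
$$\lambda^1+\lambda^2-2(n-1)=n(\alpha_1+\alpha_2-2)+\sum_i(\alpha_i-1)^2\lesssim D,\qquad|\lambda^1-\lambda^2|\lesssim D^{1/2}.$$
Choose $c_1,c_2>0$ with $c_1^2+c_2^2=1$ so that $w=c_1\varphi_1-c_2\varphi_2$ has mean zero. Write $w=l+w^\perp$, where $l$ is the projection onto linear functions. The spectral gap of $S$ gives
$$c\|w^\perp\|_{H^1}^2\le\int|\nabla w|^2-(n-1)=\frac{\lambda^1+\lambda^2}2-(n-1)+\frac{(c_1^2-c_2^2)(\lambda^1-\lambda^2)}2 .$$
Also $|c_1^2-c_2^2|=|\int(w|w|-l|l|)|\le2\|w^\perp\|_{L^2}$. Hence $\|w^\perp\|_{H^1}^2\lesssim D$.

After multiplying $w$ by a constant comparable to one, we have $\|w-\zeta\cdot\nu\|^2_{H^1}\lesssim D$ for some $\nu\in S$. Now $w\le0$ outside $V_1$ and $w\ge0$ outside $V_2$, which gives the integral estimate. For the capacity estimate, approximate each $\varphi_i$ by nonnegative Lipschitz functions supported in $V_i$, and test with $\pm2(\zeta\cdot\nu-w)/\gamma$. ∎

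### 2.2. Flatness and the volume of holes

Write $\mathcal H_\infty(G)=\inf\sum(\operatorname{diam}G_i)^{n-1}$, where the infimum is over countable covers of $G$. We first show that $f$ is close to a half-space configuration if the square function is small on a set of definite content.

**Lemma 2.3.** *Given $\theta,\eta\in(0,1)$, there is $\epsilon>0$ with the following property. Suppose that $G\subset\bar B_1$, that $\mathcal H_\infty(G)\ge\theta$, and that $\int_\epsilon^{1/\epsilon}\kappa(x,\rho)^2\,d\rho/\rho\le\epsilon$ for all $x\in G$. Then there is $\nu\in S$ such that for all $x,z\in G$,*
$$|(z-x)\cdot\nu|\le\eta,\qquad\int_{B_{1/\eta}(x)}|f(y)-\operatorname{sgn}((y-x)\cdot\nu)|\,dy\le\eta.$$

*Proof.* Suppose the lemma fails for $f_j,G_j$ with $\epsilon_j\to0$. We may assume that $\bar G_j\to G$ in Hausdorff distance, so that $\mathcal H_\infty(G)\ge\theta$.

Let $x\in G$, and let $x_j\in G_j$ tend to $x$. Put $g_j(y)=\operatorname{sgn}((y-x_j)\cdot\nu_j(x_j,|y-x_j|))$. By (2.1), $f_j-g_j\to0$ in $L^q_{loc}$ for every $q<\infty$. A rotation by angle $t$ about $x_j$ changes $g_j$ by $O(|t|)$ in $L^1_{loc}$. So the derivatives of $g_j$ along rotation fields about $x_j$ are locally bounded measures. It follows that, for $1<q<n/(n-1)$ and every rotation field $Y$ about $x$, the sequence $Y\cdot\nabla f_j$ is precompact in $W^{-1,q}_{loc}$.

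The rotation fields about two distinct points of $G$ span $\mathbb R^n$ off the line through these points. Hence $\nabla f_j$ is precompact in $W^{-1,q}_{loc}$ off that line. Since $|f_j|\le1$, a subsequence converges in $L^1_{loc}(\mathbb R^n)$ to some $f$.

For every $x\in G$, the restriction of $f$ to almost every sphere about $x$ has the form $\operatorname{sgn}(\zeta\cdot\nu_x(\rho))$. In particular $f(2x-y)=-f(y)$, so $2(x-z)$ is a period of $f$ whenever $x,z\in G$. The periods form a closed subgroup of $\mathbb R^n$ of positive $\sigma$-measure, which must contain a hyperplane $\nu^\perp$. Thus $f$ depends only on $y\cdot\nu$.

This symmetry forces $\nu_x(\rho)=\pm\nu$. After a choice of sign, $f=\operatorname{sgn}((y-x)\cdot\nu)$ for every $x\in G$. So the conclusion holds for large $j$, a contradiction. ∎

The next lemma upgrades this qualitative statement to a linear estimate away from the hyperplane.

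**Lemma 2.4** (Two centers). *Given $A\ge1$, there are $\eta_0,\delta,C>0$, depending on $n$ and $A$, with the following property. Suppose that $\int_{B_{1/\eta_0}}|f-\operatorname{sgn}y_n|\le\eta_0$. Let $x,\tilde x\in B_A$ satisfy $|x_n|,|\tilde x_n|\le\eta_0$ and $|x-\tilde x|\ge1/A$. Then*
$$\big|\{\rho\in[\tfrac1A,A]:|\nu(x,\rho)-e_n|>\tfrac1A\}\big|+\int_{B_A\cap\{|y_n|>1/A\}}|f-\operatorname{sgn}y_n|\le CH,$$
*where $H=\int_\delta^{1/\delta}(h(x,\rho)+h(\tilde x,\rho))\,d\rho/\rho$.*

*Proof.* Put $\gamma=(10A)^{-2}$, $\delta=\gamma^2/6$ and $\tilde\gamma=\gamma^3/100$. Define
$$\mathcal B=\{\rho\in[\gamma,1/\gamma]:|\nu(x,\rho)-e_n|>\gamma\},\qquad\tilde{\mathcal B}=\{\rho\in[\delta,1/\delta]:|\nu(\tilde x,\rho)-e_n|>\tilde\gamma\}.$$
Suppose $y\in B_A$, $|y_n|>1/A$ and $|y-x|\notin\mathcal B$. Then $(y-x)\cdot\nu(x,|y-x|)$ has the sign of $y_n$ and modulus at least $1/(2A)$. So it suffices to prove $|\mathcal B|\lesssim H$.

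For $\rho\in\mathcal B$, the directions $\zeta$ with $\zeta_n>\gamma/4$ and $\zeta\cdot\nu(x,\rho)<-\gamma/4$ contain a cap of radius $\gamma/4$. Let $U$ be the set of all corresponding points $x+\rho\zeta$. Then $|U|\gtrsim|\mathcal B|$, and $y_n\ge\gamma^2/5$ on $U$. The same construction at $\tilde x$ produces points where $\operatorname{sgn}y_n$ and the spherical approximation of $f$ have opposite signs. This shows that $|\tilde{\mathcal B}|\lesssim H+\eta_0$.

If $y\in U$ and $|y-\tilde x|\notin\tilde{\mathcal B}$, then $(y-\tilde x)\cdot\nu(\tilde x,|y-\tilde x|)\ge\gamma^2/10$. At such a point the two spherical approximations of $f$ have opposite signs, and both weights in the definition of $h$ are bounded below. These points therefore have measure $\lesssim H$.

For small $\eta_0$, the set $U$ stays at a definite distance from the line through $x$ and $\tilde x$. The coarea formula for $y\mapsto(|y-x|,|y-\tilde x|)$ then shows that the rest of $U$ has measure $\lesssim|\mathcal B||\tilde{\mathcal B}|$. Thus
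$$|\mathcal B|\lesssim H+|\mathcal B|(H+\eta_0).$$
Since $|\mathcal B|\le1/\gamma$, the claim follows for small $\eta_0$. ∎

### 2.3. The covering argument

Given parameters $\epsilon,b>0$, a *piece* is a triple $(E,R,M)$ with $R>0$, $M\ge0$, $\operatorname{diam}E\le R$, and $\mathcal E(x,R/\epsilon)\le M$ for all $x\in E$. Its *cost* is $R^{n-1}e^{bM}$.

**Proposition 2.5.** *There are $\epsilon,b>0$, depending only on $n$, such that every piece is covered by one $1$-Lipschitz graph and countably many pieces whose total cost is at most half of its own.*

*Proof of Theorem 2.1.* Cover the set by $C(n)$ pieces with $R=\epsilon$, and apply the proposition repeatedly. The pieces of generation $m$ have total cost at most $C2^{-m}e^{bM}$. The part of a piece that lies on its graph has measure at most $C$ times the cost of the piece. The points that lie on none of the graphs form a set of zero content. Summing over $m$ completes the proof. ∎

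*Proof of Proposition 2.5.* By scaling, take $R=1$. We choose small constants $\tau,\theta,\eta,\epsilon$ and a large constant $b$, in this order. Implicit constants depend on $n$, and from Step 2 on also on $\theta$. Write $y=(y',y_n)$, and let $B'$ denote balls in $\mathbb R^{n-1}$.

*Step 1: The graph.* Let
$$E_r=\Big\{x\in E:\int_{\epsilon r}^{1/\epsilon}\kappa(x,\rho)^2\frac{d\rho}\rho\le\epsilon\Big\}.$$
These sets shrink as $r$ decreases, and
$$\mathcal E(x,\epsilon r)\le M-\epsilon\quad\text{for }x\in E\setminus E_r. \tag{2.2}$$
So $E\setminus E_1$ is covered by pieces of total cost $C(\epsilon)e^{b(M-\epsilon)}$. If $\mathcal H_\infty(E_1)<\theta$, we are therefore done. Assume otherwise.

For $r\in\{1,\frac12,\frac14,\dots\}$, call $(x,r)$ *thick* if $x\in E_r$ and $\mathcal H_\infty(E_r\cap\bar B_r(x))\ge\theta r^{n-1}$. For a thick pair, Lemma 2.3 gives a unit vector $\nu_{x,r}$ such that $p_{x,r}(y)=(y-x)\cdot\nu_{x,r}$ satisfies
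$$\int_{B_{r/\eta}(x)}|f-\operatorname{sgn}p_{x,r}|\le\eta r^n,\qquad|p_{x,r}|\le\eta r\ \text{ on }E_r\cap\bar B_r(x). \tag{2.3}$$
Suppose $(x,r)$ and $(z,s)$ are thick, with $s\in\{r,r/2\}$ and $|x-z|\le10r$. Comparing both half-spaces with $f$ on $B_r(z)$ gives
$$|\nu_{x,r}-\nu_{z,s}|\lesssim\eta,\qquad|p_{x,r}(z)|\lesssim\eta r. \tag{2.4}$$
We may assume that $0\in E_1$ and that $\nu_{x,1}=e_n$ for all $x\in E_1$.

Let $\mathcal S$ be the set of pairs $(x,r)$ such that, for every dyadic $s\in[r,1]$, the pair $(x,s)$ is thick and $|\nu_{x,s}-e_n|\le\tau$. For $(x,r)\in\mathcal S$, the plane $\{p_{x,r}=0\}$ is the graph of an affine function $P_{x,r}$ of slope at most $2\tau$.

Put $L=100n$. We claim that for $(x,r),(z,s)\in\mathcal S$, $y'\in B'_{Lr}(x')$ and $q'\in B'_{Ls}(z')$,
$$|P_{x,r}(y')-P_{z,s}(q')|\le3\tau|y'-q'|+C_1\eta(r+s). \tag{2.5}$$
Let $t\le1$ be the least dyadic number with $t\ge\max\{r,s,|x-z|\}$. By (2.4), $|\nu_{x,r}-\nu_{x,t}|\lesssim\eta\log(2t/r)$, and likewise at $z$. So, with error $O(\eta t)$, we may replace $P_{x,r}(y')$ by $P_{x,t}(y')$, and $P_{z,s}(q')$ first by $P_{z,t}(q')$ and then by $P_{x,t}(q')$. The left side of (2.5) is thus at most $2\tau|y'-q'|+C\eta t$. Taking $y'=x'$ and $q'=z'$ shows that $t\lesssim r+s+|x'-z'|$, and (2.5) follows.

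Define
$$\psi_0(y')=\inf\big\{P_{z,s}(q')+C_1\eta s+3\tau|y'-q'|:(z,s)\in\mathcal S,\ q'\in B'_{Ls}(z')\big\},$$
$$d(y')=\inf_{(x,r)\in\mathcal S}\big(|y'-x'|+r\big).$$
The function $\psi_0$ is $3\tau$-Lipschitz. By (2.5), $|\psi_0-P_{x,r}|\le C_1\eta r$ on $B'_{Lr}(x')$ for all $(x,r)\in\mathcal S$.

Let $\tilde d\approx d$ be a regularization of the $1$-Lipschitz function $d$, with $\tilde d\le d/2$ and $|\nabla^j\tilde d|\lesssim d^{1-j}$ on $\{d>0\}$. Let $\phi$ be an even mollifier supported in $B_1'$. Let $\chi$ be a cutoff equal to $1$ on $B'_{10}$ and supported in $B'_{20}$. Set
$$\psi(y')=\chi(y')\int\psi_0\big(y'+\tilde d(y')q'\big)\phi(q')\,dq'.$$
Then $\operatorname{Lip}\psi\le C(n)\tau\le1$ and $|\psi|\lesssim\eta$. Moreover,
$$|\psi-P_{x,r}|\lesssim\eta r\ \text{ on }B'_{Lr/2}(x')\text{ for }(x,r)\in\mathcal S,\qquad|\nabla^2\psi|\lesssim\eta/d\ \text{ on }\{d>0\}. \tag{2.6}$$
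Indeed, the mollification reproduces affine functions, which gives the first bound. For the second, subtract $P_{x,r}$ for a nearby pair with $r\approx\min\{d(y'),1\}$ and differentiate the kernel. The cutoff acts only at scales comparable to one, where $\psi_0$ and the $P_{x,r}$ are $O(\eta)$.

Let $\Gamma$ be the graph of $\psi$, and put $f_\Gamma(y)=\operatorname{sgn}(y_n-\psi(y'))$.

*Step 2: The difference $f-f_\Gamma$.* Let $\mathcal T$ be the family of dyadic cubes $I\subset\mathbb R^{n-1}$, of side $\ell(I)\le1$, for which there is a point $x_I$ with $(x_I,\ell(I))\in\mathcal S$ and $\operatorname{dist}(x_I',I)\le2\ell(I)$. This family contains the parents of its members, up to side $1$. A *leaf* is a cube outside $\mathcal T$ whose parent is in $\mathcal T$. The leaves are disjoint and have total measure $\lesssim1$.

For a dyadic cube $I$, put
$$\hat I=\{y:y'\in I,\ |y_n-\psi(y')|<\ell(I)\},\qquad U_I=\{y\in\hat I:|y_n-\psi(y')|\ge\ell(I)/2\}.$$
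Let $U_I^*$ be the $\ell(I)/8$-neighborhood of $U_I$, and define
$$w(I)=\ell(I)^{-n}\int_{\hat I}|f-f_\Gamma|,\qquad v(I)=\ell(I)^{-n}\int_{U_I^*}|f-f_\Gamma|.$$
We claim that
$$\sum_{I\in\mathcal T}v(I)^2|I|\lesssim\epsilon,\qquad\sum_{I\in\mathcal T}w(I)^2|I|\lesssim\epsilon+\eta^2. \tag{2.7}$$

For $(x,r)\in\mathcal S$, thickness and (2.3) provide $q,\tilde q\in E_r\cap\bar B_r(x)$ with $|q'-\tilde q'|\ge8\theta'r$, where $\theta'=\theta'(n,\theta)\in(0,1)$. Take $\delta$ from Lemma 2.4 for a large $A=A(n,\theta)$. Let $Z_r$ be the set of points of $E_r$ that lie in $\bar B_r(x)$ for some $(x,r)\in\mathcal S$. Define
$$k_r(y')=\inf\Big\{\int_{\delta r}^{r/\delta}h(z,\rho)\frac{d\rho}\rho:z\in Z_r,\ |z'-y'|\le\theta'r\Big\},$$
with $k_r(y')=0$ if there is no such $z$. A competitor $z$ at scale $r$ is also a competitor at every larger dyadic scale. Hence $\sum_rk_r(y')^2\lesssim\epsilon$ for every $y'$. Also $k_r(y')=0$ for $|y'|>2$.

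Let $I\in\mathcal T$, $x=x_I$ and $r=\ell(I)$, and take $q,\tilde q$ as above. Let $y'\in B'_{\theta'r}(q')$ and $\tilde y'\in B'_{\theta'r}(\tilde q')$. Competitors for $k_r(y')$ and $k_r(\tilde y')$ are at least $4\theta'r$ apart. By (2.3)–(2.5), they lie in $B_{Cr}(x)$ and within $C\eta r$ of $\{p_{x,r}=0\}$. On $U_I^*$ we have $f_\Gamma=\operatorname{sgn}p_{x,r}$ and $|p_{x,r}|\ge r/8$. Lemma 2.4 therefore gives
$$v(I)\lesssim k_r(y')+k_r(\tilde y').$$
Averaging in $y'$ and $\tilde y'$ yields $v(I)^2|I|\lesssim\int_{B'_{2r}(x')}k_r^2$. Summing over $I$ proves the first bound in (2.7).

By (2.3) and (2.6), $w\lesssim\eta$ on the cubes of $\mathcal T$ and on their children. Also
$$w(I)\le v(I)+\tfrac12\cdot\big(\text{the average of }w\text{ over the children of }I\big).$$
Let $N^2$ be the second sum in (2.7), truncated at any positive side length. Minkowski's inequality gives $N\le C\epsilon^{1/2}+\frac12(N^2+C\eta^2)^{1/2}$. This proves the second bound.

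*Step 3: The slope of the graph.* We show that
$$\int|\nabla\psi|^2\lesssim\epsilon+\eta^2. \tag{2.8}$$
Fix a smooth radial function $\Phi\ge0$, supported in $B_1$, with $\Phi(0)>0$. Put $\Phi_r=r^{-n}\Phi(\cdot/r)$. With $Y=(y',\psi(y'))$, define
$$T(y',r)=(\Phi_r*f_\Gamma)(Y),\qquad\Delta_{z'}\psi(y')=\psi(y'+z')+\psi(y'-z')-2\psi(y').$$
Since $\Phi$ is even in $z'$ and in the last variable,
$$T(y',r)=-\int\!\!\int_{\psi(y')-\psi(y'-z')}^{\psi(y'+z')-\psi(y')}\Phi_r(z',t)\,dt\,dz'.$$
The inner interval has signed length $\Delta_{z'}\psi$ and lies in $\{|t|\le C(n)\tau r\}$. Thus
$$T(y',r)=-\int\Phi_r(z',0)\Delta_{z'}\psi\,dz'+O\Big(\tau r^{-n}\int_{B_r'}|\Delta_{z'}\psi|\,dz'\Big). \tag{2.9}$$
By Plancherel's theorem, the first term has norm $c(n)\|\nabla\psi\|_2$ in $L^2(dy'\,dr/r)$, with $c(n)>0$. The error term has norm at most $C(n)\tau\|\nabla\psi\|_2$. We fix $\tau=\tau(n)$ so that the error can be absorbed. It remains to prove that $\iint T^2\,dy'\,dr/r\lesssim\epsilon+\eta^2$.

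For $r\ge1/16$, (2.9) gives $\|T(\cdot,r)\|_2\lesssim\|\psi\|_2/r\lesssim\eta/r$. For $r<1/16$, the function $T(\cdot,r)$ is supported in $B'_{21}$. If in addition $r<d(y')/2$, then $|T|\lesssim\eta r/d(y')$ by (2.6). These two ranges contribute $O(\eta^2)$.

Fix $t_0>0$, and consider the remaining range $\hat d/2\le r<1/16$, where $\hat d=\max\{d(y'),t_0\}$. Choose $(x,s)\in\mathcal S$ with $2\hat d\le s<4\hat d$ and $|y'-x'|\le s$. This choice depends on $y'$ but not on $r$. Let $\hat r\in[8r,16r)$ be dyadic, so that $s\le\hat r\le1$. We split $T(y',r)$ as
$$\Phi_r*(f_\Gamma-f)(Y)+\big[\Phi_r*f(Y)-\Phi_r*f(x)\big]+\Phi_r*f(x).$$

The cubes $I$ of side $\hat r$ that meet $B_r'(y')$ belong to $\mathcal T$, and their boxes $\hat I$ cover $B_r(Y)$. The first term is bounded by a constant times the sum of their $w(I)$. By (2.7), it contributes $O(\epsilon+\eta^2)$.

For the second term, (2.4) and (2.6) give $|Y-x|\le2s$ and $|p_{x,\hat r}(Y)|\lesssim\eta s\log(2\hat r/s)$. The function $\Phi_r*\operatorname{sgn}p_{x,\hat r}$ is a $C/r$-Lipschitz function of $p_{x,\hat r}$. By (2.3), $\Phi_r*(f-\operatorname{sgn}p_{x,\hat r})$ has gradient $O(\eta/r)$ on $B_{2\hat r}(x)$. So the second term is $O(\eta(s/r)^{1/2})$, and it contributes $O(\eta^2)$.

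Finally, $|\Phi_r*f(x)|\lesssim\int_0^1a(x,ru)u^{n-1}\,du$. The part where $ru<\epsilon s$ is $O((\epsilon s/r)^n)$. Since $x\in E_s$, Minkowski's inequality bounds the rest by $C\epsilon^{1/2}$ in $L^2(dr/r)$. So the third term contributes $O(\epsilon)$. Letting $t_0\to0$ proves (2.8).

*Step 4: Points that stop for a geometric reason.* For $x\in E_1$, let $r_x=\inf\{r:(x,r)\in\mathcal S\}$. If $r_x=0$, then $x\in\Gamma$ by (2.6). Otherwise one of the following holds:

- (a) $x\notin E_{r_x/2}$;
- (b) $x\in E_{r_x/2}$, but $(x,r_x/2)$ is not thick;
- (c) $(x,r_x/2)$ is thick, but $|\nu_{x,r_x/2}-e_n|>\tau$.

Among the points of types (b) and (c), select disjoint balls $B'_{r_i/20}(x_i')$, where $r_i=r_{x_i}$, greedily in order of decreasing radius. For each point $x$ of these types there is $i$ with $r_x\le r_i$ and $|x'-x_i'|\le r_i/10$. By (2.5), it follows that $x\in E_{r_i/2}\cap\bar B_{r_i/2}(x_i)$.

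Disjointness gives $\sum r_i^{n-1}\le C(n)$. So the sets $E_{r_i/2}\cap\bar B_{r_i/2}(x_i)$ with $x_i$ of type (b) have total content at most $C(n)\theta$.

If $x_i$ is of type (c), then $|\nabla P_{x_i,r_i}|\ge\tau/4$ by (2.4). Testing (2.6) against the gradient of a bump function gives $\int_{B'_{r_i/20}(x_i')}|\nabla\psi|^2\gtrsim\tau^2r_i^{n-1}$. By (2.8), these radii satisfy $\sum r_i^{n-1}\lesssim\epsilon+\eta^2$.

Now fix $\theta$, then $\eta$, then $\epsilon$. The points of types (b) and (c) are covered by pieces of total cost at most $\frac14e^{bM}$.

*Step 5: Points that have spent part of the square function.* Let $x\notin\Gamma$ be of type (a). Since $|x_n-\psi(x')|\lesssim\eta r_x$, we have $x\in U_I$ for a dyadic cube $I$ with $\ell(I)\le r_x$. Every dyadic cube that contains $x'$ and has side in $[r_x,1]$ lies in $\mathcal T$.

If $I\notin\mathcal T$, then $x\in\hat I_0$ for a leaf $I_0$ with $\ell(I_0)\le r_x/2$. By (2.2), $\mathcal E(x,\epsilon\ell(I_0))\le M-\epsilon$. The leaves have bounded total measure, so all such points are covered by pieces of total cost $C(\epsilon)e^{b(M-\epsilon)}$.

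Suppose instead that $I\in\mathcal T$, and write $\ell=\ell(I)$. Then $f_\Gamma$ is constant on $B_{\ell/8}(x)\subset U_I^*$. Let $j\ge3$ be the least integer for which the average of $|f-f_\Gamma|$ over $B_{2^{-j}\ell}(x)$ is at least $1/4$. For $3\le i<j$, the average of $f$ over $B_{2^{-i}\ell}(x)$ has modulus greater than $3/4$. Hence
$$\int_{2^{-i-1}\ell}^{2^{-i}\ell}a(x,\rho)^2\frac{d\rho}\rho\ge c(n).$$
So $j$ is finite, and $\mathcal E(x,2^{-j}\ell)\le M-c(n)(j-3)$. Together with (2.2), this gives
$$\mathcal E(x,\epsilon2^{-j}\ell)\le M-c_\epsilon j$$
for some $c_\epsilon=c_\epsilon(n,\epsilon)>0$.

For fixed $I$ and $j$, a maximal $2^{1-j}\ell$-separated set of such points has $N\lesssim2^{jn}v(I)$ elements. As $N$ is an integer, $N\le N^2\lesssim4^{jn}v(I)^2$. These points are therefore covered by pieces of total cost $C(\epsilon)4^{jn}v(I)^2|I|e^{b(M-c_\epsilon j)}$.

We sum using (2.7). The pieces in this step, together with those that cover $E\setminus E_1$, cost at most
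$$C(\epsilon)\,e^{bM}\Big(e^{-b\epsilon}+\sum_{j\ge3}4^{jn}e^{-bc_\epsilon j}\Big).$$
This is at most $\frac14e^{bM}$ when $b$ is large, which completes the proof. ∎

## 3. The positivity set of the Alt-Caffarelli-Friedman formula

In this section $n\ge3$ and $f=1_{\Omega_1}-1_{\Omega_2}$. In Section 3.1 we pass from spherical eigenvalues to weak double cones, and in Section 3.2 from weak double cones to harmonic measure. The conclusions are drawn in Section 3.3, and the three dimensional example is given in Section 3.4.

### 3.1. Slicing capacity by spheres

Let $g(s)=s^{3-n}$ for $n\ge4$, and $g(s)=\log(10/s)$ for $n=3$. The Green function of $1-\Delta$ on $S$ is at most $Cg(|\zeta-\tilde\zeta|)$. For a measure $\mu$ on $B_2$, put
$$\mathcal I(\mu)=\iint\frac{g(|y-\tilde y|)}{|y-\tilde y|}\,d\mu(y)\,d\mu(\tilde y).$$
This is the Newtonian energy when $n\ge4$. When $n=3$ it carries an extra logarithm. For compact $K$, write $K_{z,\rho}=\{\zeta\in S:z+\rho\zeta\in K\}$.

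**Lemma 3.1.** *Let $\gamma\in(0,1)$. Let $G\subset B_1$ be a Borel subset of the graph of a $\gamma/100$-Lipschitz function vanishing at $0$. Let $\mu$ be a probability measure of finite energy $\mathcal I(\mu)$ on a compact set $K\subset\bar B_1\cap\{y_n\ge\gamma\}$. Then*
$$\sigma(G)^2\le C(n,\gamma)\,\mathcal I(\mu)\int_G\int_{\gamma/2}^3\operatorname{cap}(K_{z,\rho})\,d\rho\,d\sigma(z).$$

*Proof.* Mollifying $\mu$ increases $\mathcal I$ by at most a constant factor. The slice capacities of the closed $t$-neighborhoods of $K$ are bounded, and they decrease to those of $K$ as $t\to0$. So we may assume that $\mu$ has a continuous density $q$, at the price of enlarging $K$ slightly.

Let $m_{z,\rho}=q(z+\rho\zeta)\rho^{n-1}d\zeta$, and let $\mathcal I_{z,\rho}$ be its energy for the kernel $g$. Duality between $H^1(S)$ and $H^{-1}(S)$ gives $m_{z,\rho}(S)^2\lesssim\operatorname{cap}(K_{z,\rho})\,\mathcal I_{z,\rho}$. Also $\int m_{z,\rho}(S)\,d\rho=1$. By the Cauchy-Schwarz inequality, it suffices to prove
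$$\int_G\int\mathcal I_{z,\rho}\,d\rho\,d\sigma(z)\lesssim\mathcal I(\mu).$$

Truncating $g$ and using the continuity of $q$, we obtain
$$\int\mathcal I_{z,\rho}\,d\rho\lesssim\liminf_{t\to0}\frac1t\iint_{||y-z|-|\tilde y-z||<t}g(|y-\tilde y|)\,d\mu(y)\,d\mu(\tilde y).$$
By Fatou's lemma, we need only show that for $y,\tilde y\in K$,
$$\sigma\big(\{z\in G:||y-z|-|\tilde y-z||<t\}\big)\lesssim t/|y-\tilde y|. \tag{3.1}$$

Let $e=(\tilde y-y)/|\tilde y-y|$ and $\bar y=(y+\tilde y)/2$. On the set in (3.1) we have $|e\cdot(z-\bar y)|\le3t/|y-\tilde y|$. If $|e'|>\gamma/20$, then $e\cdot(z-\bar y)$ increases at rate at least $\gamma/25$ as $z$ moves along the graph in direction $e'$. Fubini's theorem then gives (3.1). If $|e'|\le\gamma/20$, then $|e\cdot(z-\bar y)|\ge\gamma/2$ on $G$. In that case the set is empty unless $t\gtrsim|y-\tilde y|$, and (3.1) holds again. ∎

We now combine this lemma with the results of Section 2.

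**Proposition 3.2.** *Let $\Omega_1,\Omega_2$ be disjoint open sets. For $\sigma$-a.e. $x\in\mathcal L$, there is $\nu_x\in S$ such that $f(x+ry)\to\operatorname{sgn}(y\cdot\nu_x)$ in $L^1_{loc}$ as $r\to0$. Moreover:*

*(a) If $n\ge4$, then for $\sigma$-a.e. $x\in\mathcal D$ we have $W(x,\nu_x,\gamma)<\infty$ for all $\gamma\in(0,1)$.*

*(b) If (1.3) holds, then $\sigma$-a.e. $x\in\mathcal L$ is a tangent point.*

*Proof.* The functions $\alpha_i$ are upper semicontinuous, so $\mathcal L$ and $\mathcal D$ are Borel sets. By Theorem 1.1 and Egorov's theorem, it suffices to consider a compact subset $G$ of a $C^1$ hypersurface on which $\int_0^r\Lambda^2\,d\rho/\rho\to0$ uniformly as $r\to0$. For (a), we may also assume that $\int_0^1D\,d\rho/\rho$ is bounded on $G$.

Let $x$ be a density point of $G$. Lemma 2.3 applies to $G\cap\bar B_r(x)$ for small $r$, with $\eta\to0$ as $r\to0$. So $f(x+r\,\cdot)$ is close to $\operatorname{sgn}(y\cdot\nu)$, where $\nu$ is close to one of the two unit normals at $x$. By continuity in $r$, the choice of normal is eventually constant. This gives $\nu_x$.

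Fix $\gamma$, and let
$$K^r=\{y\in X(\nu_x,\gamma):\tfrac12\le|y|\le1,\ x+ry\notin\Omega_1\}.$$
We claim that there is $\delta=\delta(n,\gamma)$ such that, for all small $r$ and every probability measure $\mu$ on $K^r$,
$$\frac1{\mathcal I(\mu)}\le C(n,\gamma)\,r^{1-n}\int_{G\cap B_r(x)}m(z,r)\,d\sigma(z),\qquad m(z,r)=\int_{\delta r}^{r/\delta}D(z,\rho)\frac{d\rho}\rho. \tag{3.2}$$

Rescale so that $x=0$, $r=1$ and $\nu_x=e_n$, and write $K=K^r$. For $z\in G\cap B_1$, the slice $K_{z,\rho}$ is empty unless $\gamma/4\le\rho\le2$, and it is contained in $\{\zeta_n\ge\gamma/8\}\setminus V_1(z,\rho)$.

Suppose that $|\nu(z,\rho)-e_n|\le\gamma/32$ and that $D(z,\rho)$ is small. By (2.1), the direction in Lemma 2.2 is then within $\gamma/16$ of $e_n$. Hence $\operatorname{cap}(K_{z,\rho})\lesssim D(z,\rho)$. The same bound is trivial when $D(z,\rho)$ is not small.

Since $h\lesssim D$, Lemma 2.4 shows that the remaining radii have measure $\lesssim m(z,1)+m(\tilde z,1)$, for every $\tilde z\in G\cap B_1$ with $|z-\tilde z|\ge1/10$. These points $\tilde z$ form a set of measure comparable to one. Averaging over them and integrating in $z$ gives
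$$\int_{G\cap B_1}\int\operatorname{cap}(K_{z,\rho})\,d\rho\,d\sigma(z)\lesssim\int_{G\cap B_1}m(z,1)\,d\sigma(z).$$
Lemma 3.1, applied with $\gamma/2$, now gives (3.2). The same estimate holds for $\Omega_2$ and the opposite cone.

If $n\ge4$, the supremum over $\mu$ of the left side of (3.2) is comparable to $\operatorname{Cap}(K^r)$. Sum the right side over dyadic $r\le\delta$ and integrate over $x\in G$. The result is at most $C\int_G\int_0^1D\,\frac{d\rho}\rho\,d\sigma$, which is finite. This proves (a).

For (b), the right side of (3.2) tends to zero with $r$, because $D\le\Lambda$. Suppose that a point of $\partial\Omega_1\cup\partial\Omega_2$ lies in $x+X(\nu_x,2\gamma)$, at distance $3r/4$ from $x$. Then (1.3) and Frostman's lemma give a probability measure on $K^r$ with $\mathcal I(\mu)\le C$, where $C$ does not depend on $r$. This is impossible for small $r$. So near $x$ the punctured cone contains no boundary points, and by the blow-up it lies in $\Omega_1$. The opposite cone is treated in the same way. ∎

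### 3.2. Weak double cones and harmonic measure

**Proposition 3.3.** *Let $\Omega_1,\Omega_2$ be disjoint domains. Then $\mathcal W$ is rectifiable, and $\sigma|_{\mathcal W}\ll\omega_i$ for $i=1,2$.*

*Proof.* Recall that $|K|\lesssim\operatorname{Cap}(K)^{n/(n-2)}$. So at a point of $\mathcal W$, the two cones are filled by $\Omega_1$ and $\Omega_2$ up to sets of density zero. In particular, $\mathcal W\subset\partial\Omega_1\cap\partial\Omega_2$.

After narrowing the cones, we split $\mathcal W$ into countably many Borel sets $G$ of small diameter. On each of them $e$ and $\gamma$ are fixed, $W(\cdot,e,\gamma)$ is bounded, and the exceptional densities are uniformly small at all scales below $10\operatorname{diam}G$. Suppose that distinct points $x,\tilde x\in G$ satisfy $\tilde x-x\in X(e,\frac{1+\gamma}2)$. Then a ball about their midpoint, of radius comparable to $|x-\tilde x|$, lies mostly in both $\Omega_1$ and $\Omega_2$. This is impossible, so $G$ lies on a Lipschitz graph $\Gamma$ in direction $e$.

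Let $F\subset G$ be Borel, with $\sigma(F)>0$. We show that $\omega_1(F)>0$; the argument for $\omega_2$ is the same. Let $O$ be the bounded Lipschitz domain above $\Gamma$ in a large cylinder. Let $\omega_O^z$ be its harmonic measure, and fix a pole $o\in O$ away from $\Gamma$. By Dahlberg's theorem [Da], $\omega_O^o(F)>0$.

Cover the part of $O$ near $F$ by closed balls $Q=\bar B_{c\ell_Q}(\xi_Q+\ell_Qe)$ of bounded overlap, where $\xi_Q\in\Gamma$. Put $\Delta_Q=\Gamma\cap B_{c\ell_Q}(\xi_Q)$. We take $c$ so small that $2Q\subset O$, and that $Q\subset x+X(e,\gamma)$ for all $x\in\Delta_Q$. We use two standard estimates in Lipschitz domains [JK]. For $z\in Q$ and Borel $F'\subset\Delta_Q$,
$$\ell_Q^{n-2}G_O(o,z)\lesssim\omega_O^o(\Delta_Q),\qquad\omega_O^z(F')\gtrsim\omega_O^o(F')/\omega_O^o(\Delta_Q),$$
where $G_O$ is the Green function of $O$.

Call $Q$ *good* if $\omega_O^o(\Delta_Q\cap F)\ge\frac12\omega_O^o(\Delta_Q)$. If $Q$ is not good, the second estimate gives $\omega_O^z(F)\le1-c'$ on $Q$, for a fixed $c'>0$.

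Let $Z_t$ be Brownian motion started at $o$, and let $t_*$ be its exit time from $O$. By the first estimate, $Z$ hits $Q\setminus\Omega_1$ before time $t_*$ with probability at most
$$C\,\omega_O^o(\Delta_Q)\,\ell_Q^{2-n}\operatorname{Cap}(Q\setminus\Omega_1).$$
The sum of these bounds over the good balls is at most $C\int_FW(x,e,\gamma)\,d\omega_O^o(x)$, which is finite. By the Borel-Cantelli lemma, almost surely only finitely many of the corresponding sets $Q\setminus\Omega_1$ are hit.

On the event $\{Z_{t_*}\in F\}$, the martingale $\omega_O^{Z_t}(F)$ tends to $1$ almost surely as $t\uparrow t_*$. So the path eventually visits only good balls. Almost surely on this event, therefore, $Z_t\in\Omega_1$ for all $t$ in a final interval before $t_*$. The event has positive probability. The Markov property at a rational time gives a point $z\in\Omega_1$ from which Brownian motion exits $\Omega_1$ in $F$ with positive probability. Hence $\omega_1(F)>0$. ∎

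### 3.3. Proofs of Theorem 1.4(1)–(3) and Corollary 1.3

We begin with two standard consequences of the ACF formula and of the identity $\Delta u_i=\omega_i$, which holds away from the poles.

**Lemma 3.4.** *We have $\mathcal J\subset\mathcal D$. Also, if $F$ is a rectifiable Borel set with $\sigma|_F\ll\omega_1$ and $\sigma|_F\ll\omega_2$, then $\sigma(F\setminus\mathcal J)=0$.*

*Proof.* Let $x\in\mathcal J$, so that $x\notin\Omega_1\cup\Omega_2$. Exhaust $\Omega_i$ by smooth bounded subdomains. Their Green functions are continuous, subharmonic and uniformly bounded near $x$. They converge to $u_i$ weakly in $H^1$ near $x$, and the corresponding characteristic constants are at least $\alpha_i$.

For these functions, the ACF formula satisfies $(\log J_x)'\ge2D(x,r)/r$. Its value at a fixed small radius $R$ is controlled by their supremum. See [ACF] and [AKN1, Section 2]. By lower semicontinuity,
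$$J_x(r)\le C\exp\Big(-2\int_r^RD(x,\rho)\frac{d\rho}\rho\Big),$$
so $x\in\mathcal D$.

For the second claim, we may assume that $F$ lies on a Lipschitz graph. By differentiation of measures, $\liminf_{r\to0}r^{1-n}\omega_i(B_r(x))>0$ at $\sigma$-a.e. $x\in F$. Testing $\Delta u_i=\omega_i$ against a cutoff function gives
$$\frac{\omega_i(B_r(x))}{r^{n-1}}\lesssim\frac1{r^n}\int_{B_{2r}(x)}|\nabla u_i|\lesssim\Big(\frac1{r^2}\int_{B_{2r}(x)}\frac{|\nabla u_i|^2}{|y-x|^{n-2}}\Big)^{1/2}.$$
Hence $x\in\mathcal J$. ∎

*Proof of Theorem 1.4(1)–(3).* Proposition 3.3 and Lemma 3.4 give $\mathcal W\subset\mathcal J\subset\mathcal D$ up to null sets. For $n\ge4$, Proposition 3.2(a) closes the cycle. This proves (1) and (3) in these dimensions.

For $n=3$, consider the cylinders $\Omega_i\times\mathbb R\subset\mathbb R^4$ and the functions $u_i$, extended independently of $x_4$. Integrating in $x_4$ shows that their ACF formula at $(x,x_4)$ and radius $r$ is at least $cJ_x(r/2)$. The proof of Lemma 3.4 then shows that $\mathcal J\times\mathbb R$ lies in the set $\mathcal D$ of the cylinders.

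Apply Proposition 3.2(a) in $\mathbb R^4$. The blow-up direction is $(\nu_x,0)$, and
$$\operatorname{Cap}_{\mathbb R^4}(K\times[0,t])\gtrsim t\operatorname{Cap}_{\mathbb R^3}(K).$$
Consequently,
$$W(x,\nu_x,\gamma)<\infty\quad\text{for all }\gamma\in(0,1),\text{ at }\sigma\text{-a.e. }x\in\mathcal J. \tag{3.3}$$
This proves (1) for $n=3$.

We turn to (2). Proposition 3.3 gives $\sigma|_{\mathcal W}\ll\omega_1\wedge\omega_2$. For the converse, let $E\subset\partial\Omega_1\cap\partial\Omega_2$ be a Borel set that carries $\omega_1\wedge\omega_2$, and on which $\omega_1$ and $\omega_2$ are mutually absolutely continuous. The main theorem of [AMTV] states that such a set contains a rectifiable set $F$, with $\omega_i(E\setminus F)=0$, on which $\omega_1$, $\omega_2$ and $\sigma$ are mutually absolutely continuous. By Lemma 3.4 and (1), $\sigma(F\setminus\mathcal W)=0$. Thus $\omega_1\wedge\omega_2\ll\sigma|_{\mathcal W}$. ∎

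*Proof of Corollary 1.3.* One inclusion is Proposition 3.2(b). Conversely, a tangent point is a weak double cone point for one of the countably many pairs of components of $\Omega_1$ and $\Omega_2$. By Proposition 3.3 and Lemma 3.4, almost every such point lies in the set $\mathcal D$ of that pair. Passing to components increases $D$, so the point lies in $\mathcal D\subset\mathcal L$. ∎

### 3.4. The three dimensional example

The example rests on the following fact. A ball of radius $\rho$ in $\mathbb R^3$ has Newtonian capacity comparable to $\rho$, while the capacities of its spherical slices integrate to only $\rho/\log(1/\rho)$.

*Proof of Theorem 1.4(4).* Let $\rho_k=1/(k\log k)$. Let $\Omega_2=\{y_3<0\}$, and let $\Omega_1$ be the half-space $\{y_3>0\}$ with the balls
$$\bar B_{\rho_k2^{-k}}(z),\qquad z\in2^{-k}(\mathbb Z^2\times\{1\}),\quad k\ge10,$$
removed. The larger balls $B_{2^{-k-2}}(z)$ are pairwise disjoint.

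Let $x_3=0$. Then $\nu_x=e_3$, and the cone $x+X(e_3,1/2)$ contains a removed ball of every generation $k$, at distance comparable to $2^{-k}$. Thus
$$W(x,e_3,1/2)\gtrsim\sum_k\rho_k=\infty.$$
Since $\mathcal J\subset\{x_3=0\}$, (3.3) gives $\sigma(\mathcal J)=0$. Parts (1) and (2) then give $\omega_1\perp\omega_2$.

It remains to show that $x\in\mathcal D$. Fix $r<1$. For each removed ball that meets $\partial B_r(x)$, take the logarithmic cutoff that vanishes on it and equals $1$ outside $B_{2^{-k-2}}(z)$. The restriction of this cutoff to the two dimensional sphere has Dirichlet energy $\lesssim1/\log(1/\rho_k)$. Let $\chi$ be the product of these cutoffs, regarded as a function on $S$, and let $\varphi=\zeta_3^+$. Then
$$\int_S\big(|\nabla(\varphi\chi)|^2-2(\varphi\chi)^2\big)=\int_S\varphi^2|\nabla\chi|^2\lesssim\sum\frac{(2^{-k}/r)^2}{\log(1/\rho_k)},$$
where the sum runs over the removed balls that meet $\partial B_r(x)$. The same sum bounds $\int_S\varphi^2(1-\chi^2)$, up to a constant. When the sum is small, $\varphi\chi$ is an admissible test function for $V_1(x,r)$ with $L^2$ norm comparable to one. Since $\alpha_2=1$, it follows that $D(x,r)$ is at most a constant times this sum.

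Each ball meets $\partial B_r(x)$ only for $r$ in an interval of length $2\rho_k2^{-k}$ about $|z-x|$. Therefore
$$\int_0^1D(x,r)\frac{dr}r\lesssim\sum_k\frac{\rho_k}{\log(1/\rho_k)}\sum_z\Big(\frac{2^{-k}}{|z-x|}\Big)^3\lesssim\sum_k\frac1{k\log^2k}<\infty.$$
So $\mathcal D$ contains the plane $\{x_3=0\}$. ∎

## References

[ACF] H. W. Alt, L. A. Caffarelli, and A. Friedman, *Variational problems with two phases and their free boundaries*, Trans. Amer. Math. Soc. 282 (1984).

[AKN1] M. Allen, D. Kriventsov, and R. Neumayer, *Sharp quantitative Faber-Krahn inequalities and the Alt-Caffarelli-Friedman monotonicity formula*, Ars Inven. Anal. (2023), Paper No. 1.

[AKN2] M. Allen, D. Kriventsov, and R. Neumayer, *Rectifiability and uniqueness of blow-ups for points with positive Alt-Caffarelli-Friedman limit*, Math. Ann. 391 (2025), 6251–6289.

[AMT] J. Azzam, M. Mourgoglou, and X. Tolsa, *Mutual absolute continuity of interior and exterior harmonic measure implies rectifiability*, Comm. Pure Appl. Math. 70 (2017).

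[AMTV] J. Azzam, M. Mourgoglou, X. Tolsa, and A. Volberg, *On a two-phase problem for harmonic measure in general domains*, Amer. J. Math. 141 (2019).

[BCGJ] C. J. Bishop, L. Carleson, J. B. Garnett, and P. W. Jones, *Harmonic measures supported on curves*, Pacific J. Math. 138 (1989).

[BDV] L. Brasco, G. De Philippis, and B. Velichkov, *Faber-Krahn inequalities in sharp quantitative form*, Duke Math. J. 164 (2015).

[Bi1] C. J. Bishop, *A characterization of Poissonian domains*, Ark. Mat. 29 (1991).

[Bi2] C. J. Bishop, *Some questions concerning harmonic measure*, in Partial Differential Equations with Minimal Smoothness and Applications, Springer, 1992.

[BJ] C. J. Bishop and P. W. Jones, *Harmonic measure, $L^2$ estimates and the Schwarzian derivative*, J. Anal. Math. 62 (1994).

[CET] E. Casey, M. Engelstein, and T. Toro, *Characterizing higher-dimensional Hölder domains via spherical geometric functions*, arXiv:2610.13866.

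[CTV] E. Casey, X. Tolsa, and M. Villa, *Quantitative Carleson's conjecture for Ahlfors regular domains*, preprint.

[Da] B. E. J. Dahlberg, *Estimates of harmonic measure*, Arch. Rational Mech. Anal. 65 (1977).

[Do] J. L. Doob, *Classical Potential Theory and Its Probabilistic Counterpart*, Springer, 1984.

[FH] S. Friedland and W. K. Hayman, *Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions*, Comment. Math. Helv. 51 (1976).

[FTV1] I. Fleschler, X. Tolsa, and M. Villa, *Carleson's $\varepsilon^2$ conjecture in higher dimensions*, Invent. Math. (2025).

[FTV2] I. Fleschler, X. Tolsa, and M. Villa, *Faber-Krahn inequalities, the Alt-Caffarelli-Friedman formula, and Carleson's $\varepsilon^2$ conjecture in higher dimensions*, preprint.

[JK] D. Jerison and C. E. Kenig, *Boundary behavior of harmonic functions in non-tangentially accessible domains*, Adv. Math. 46 (1982).

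[JTV] B. Jaye, X. Tolsa, and M. Villa, *A proof of Carleson's $\varepsilon^2$-conjecture*, Ann. of Math. 194 (2021).

[KPT] C. Kenig, D. Preiss, and T. Toro, *Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions*, J. Amer. Math. Soc. 22 (2009).

[Lg] J.-C. Léger, *Menger curvature and rectifiability*, Ann. of Math. 149 (1999).

[Lw] J. L. Lewis, *Uniformly fat sets*, Trans. Amer. Math. Soc. 308 (1988).

[M] P. Mattila, *Integralgeometric properties of capacities*, Trans. Amer. Math. Soc. 266 (1981).

[NV] A. Naber and D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

[T] X. Tolsa, *Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions*, arXiv:2607.16457.
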